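\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Tr}{Tr}

\title[Lifting problem over totally real orders]{Lifting problem over totally real orders and the number of unrepresented elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, with two exceptions, a totally real order of degree $d\ge2$ and discriminant $\Delta$ contains $\gg_d\Delta^{(d+1)/(2d-2)}$ non-associated totally positive elements of norm $\gg_d\Delta^{d/(d-1)}$ that are not represented by any positive definite quadratic form with rational integer coefficients. Both exponents are optimal in every degree. The exceptions are $\Z[\zeta_5+\zeta_5^{-1}]$ and $\Z[\zeta_7+\zeta_7^{-1}]$. We also find the optimal exponents for forms defined over an arbitrary totally real base field.
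\end{abstract}

\maketitle

\section{Introduction}

Every totally real number field has an analogue of the four-square theorem: some totally positive quadratic form is \emph{universal}, i.e., represents all its totally positive integers \cite{HKK}. However, the coefficients of such a form can rarely be rational. The sum of three squares is universal over $\Q(\sqrt5)$ by a theorem of Maa\ss\ \cite{Ma}, but Siegel \cite{Si} showed that sums of squares do not suffice in any further totally real field besides $\Q$.

The lifting problem of Kala and Yatsyna \cite{KY1} asks the same question for all \emph{$\Z$-forms}, that is, positive definite quadratic forms with coefficients in $\Z$. They found a universal $\Z$-form over $\Q(\zeta_7+\zeta_7^{-1})$, proved that there are no other examples among the fields of degree $2,3,4,5,7$ with principal codifferent, and suggested that there may be none at all. Cubic and biquadratic fields were treated by Kim--Lee \cite{KL} (see also \cite{GT}), and all fields of degree at most $5$ in \cite{KY2}. In each fixed degree there are only finitely many examples \cite{KY2}, and Kala--Kim--Lee \cite{KKL} extended this to forms over any fixed base field.

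In this article we determine by how much $\Z$-forms fail to be universal. We work with arbitrary orders.

\begin{theorem}\label{t:main}
For each $d\ge2$ there is $c(d)>0$ with the following property. Let $\co$ be an order of discriminant $\Delta$ in a totally real field of degree $d$, different from $\Z[\zeta_5+\zeta_5^{-1}]$ and $\Z[\zeta_7+\zeta_7^{-1}]$. Then $\co$ contains at least
\[c(d)\,\Delta^{\frac{d+1}{2d-2}}\]
pairwise non-associated totally positive elements, each of norm at least $c(d)\Delta^{d/(d-1)}$, that are not represented over $\co$ by any $\Z$-form. Neither exponent can be increased for any $d$.
\end{theorem}

This combines two independent results. The first one identifies the exceptional orders. Already for maximal orders, it removes both the restriction on the degree and the hypothesis on the codifferent from \cite[Theorem 1.2]{KY1}.

\begin{theorem}\label{t:class}
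Let $\co$ be an order in a totally real number field. If each totally positive element of $\co$ is represented over $\co$ by some $\Z$-form, then $\co$ is $\Z$, $\Z[\zeta_5+\zeta_5^{-1}]$, or $\Z[\zeta_7+\zeta_7^{-1}]$.
\end{theorem}

The second one deals with large discriminants. It holds over any base field, and so it gives a sharp quantitative form of the finiteness theorem of \cite{KKL}.

\begin{theorem}\label{t:count}
Fix a totally real field $F$ and $m\ge2$. Let $K/F$ be a totally real extension of degree $m$. For an order $\co\supset\co_F$ in $K$ of absolute discriminant $\Delta$, let $\mathcal E(\co)$ be the set of totally positive elements of $\co$ that are not represented over $\co$ by any totally positive form with coefficients in $\co_F$.

a) If $\Delta$ is sufficiently large, then $\mathcal E(\co)$ contains $\gg\Delta^{(m+1)/(2m-2)}$ pairwise non-associated elements of norm $\gg\Delta^{m/(m-1)}$. All the constants depend only on $F$ and $m$.

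b) For every $K$ and $\epsilon>0$ there are orders $\co\supset\co_F$ in $K$ with arbitrarily large $\Delta$ such that the elements of $\mathcal E(\co)$ have norms $\ll_K\Delta^{m/(m-1)}$ and form $\ll_K\Delta^{(m+1)/(2m-2)+\epsilon}$ classes modulo $\co^{\times2}$.
\end{theorem}

Most of the article is taken up by Theorem \ref{t:class}. In Section \ref{s:2} we bound traces of tensor products by Hermite constants, as in Kitaoka's theory of lattices of $E$-type \cite[Chapter 7]{Ki}. This theory was brought to the lifting problem in \cite{KY1}, but the estimates that we need hold in every rank. In Section \ref{s:3} they yield units of all signatures and a gap for the norms of non-units.

We then argue by descent, following Siegel's idea \cite{Si} of considering elements of least trace outside a subfield. The same idea underlies the recent proof of Kitaoka's conjecture \cite{KKOY}. However, the elements $x^2\pm x+1$ that drive these arguments are values of a $\Z$-form, and so we need substitutes. If $\co$ contains $\theta=-\zeta_p-\zeta_p^{-1}$ with $p=5$ or $7$, we use $x^2+\theta x+1$ (Section \ref{s:4}). Otherwise we obtain small non-units from Hilbert reciprocity (Section \ref{s:5}). This part uses the Liang--Wu trace bound \cite{LW} and several auxiliary functions of the kind introduced by Smyth \cite{Sm}.

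Theorem \ref{t:count} is proved in Section \ref{s:6} using a theorem of McMullen \cite{Mc}. For sums of squares in real quadratic orders, the norm threshold $\Delta^2$ goes back to Peters \cite{Pe}.

Let us note what we do not prove. The orders in Theorem \ref{t:count}b) are not maximal, and our constant $c(d)$ depends on $d$. In particular, we leave the following open.

\medskip
\textbf{Question.} \textit{Is there an absolute constant $c>0$ such that each order in Theorem \ref{t:main} has at least $\Delta^c$ classes of unrepresented elements?}

\section{Preliminaries}\label{s:2}

Let $\co$ be an order in a totally real field $K$ of degree $d$. We write $\alpha\succ\beta$ if $\alpha-\beta$ is totally positive, and $\co^+$ for the set of totally positive elements of $\co$. Units and squares are always meant in $\co$, and $\alpha$ is \emph{decomposable} if it is a sum of two elements of $\co^+$. It is convenient to normalize the trace and norm as
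\[\tau(\alpha)=\tfrac1d\Tr(\alpha),\qquad\nu(\alpha)=|\mathrm N(\alpha)|^{1/d}.\]
For $\alpha,\beta\succ0$ we have $\nu(\alpha)\le\tau(\alpha)$ and $\nu(\alpha+\beta)\ge\nu(\alpha)+\nu(\beta)$.

We use the following facts on Hermite constants \cite{CS}. For $k\le8$ we have $\gamma_k^k=1,\frac43,2,4,8,\frac{64}3,64,256$, and for $k=3,6,7,8$ the only optimal lattices are $A_3,E_6,E_7,E_8$. Further, $\gamma_9<2.15$ \cite{CE}, and $\gamma_k\le\frac2\pi\Gamma(2+\frac k2)^{2/k}$ by Blichfeldt's theorem. The last bound divided by $k$ is decreasing.

Put $c_1=1$, $c_2=\frac32$, and $c_k=2$ for $k\ge3$.

\begin{lemma}\label{l:trace}
Let $G$ be the Gram matrix of an even positive definite lattice of rank $k$ and determinant $D$, and let $\kappa=kD^{1/k}/(2\gamma_k)$. Let $q$ be a real positive definite form on $\Z^k$ with Gram matrix $G_q$ and successive minima $\lambda_1\le\dots\le\lambda_k$ (values of $q$). Put $S(q)=\frac12\operatorname{tr}(GG_q)$.

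a) $S(q)\ge\kappa(\lambda_1\cdots\lambda_k)^{1/k}$. For $k\ge6$ we have $\kappa^2>5$, except for $E_6,E_7,E_8$, where $\kappa=2.16\ldots,\ 2.13\ldots,\ 2$.

b) $S(q)\ge c_k\lambda_1$. More generally, if a semidefinite form $q'$ comes from a definite form with minimum $\lambda$ on a free quotient of $\Z^k$ of rank $j$, then $S(q')\ge c_j\lambda$.

c) If $k\ge6$, then $S(q)\ge\lambda_1+\lambda_4$.
\end{lemma}

\begin{proof}
a) Apply the AM--GM inequality to the eigenvalues of $GG_q$, and then Minkowski's second theorem. For $k=6,7,8$ we have $D\ge(2/\gamma_k)^k=3,2,1$, with equality only for $E_k$. Otherwise $D\ge4,3,3$, as $D\not\equiv2\pmod4$ in even rank. For $k=9,10,11$ we have $D\ge2$. The bounds on $\gamma_k$ give $\kappa^2>5$ in all these cases and for $k\ge12$.

b) From $D\ge(2/\gamma_k)^k$ we get $\kappa\ge k/\gamma_k^2$, which together with a) covers $k\ne3$. If $k=3$, then either $D\ge6$ and $\kappa>2$, or $G$ is equivalent to $x^2+y^2+z^2+(x+y+z)^2$ and $2S(q)$ is a sum of four non-zero values of $q$. For $q'$, change the basis so that its Gram matrix is supported on a $j\times j$ block, and use the corresponding block of $G$.

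c) Let $\lambda_4=1$ and $P=\lambda_1\lambda_2\lambda_3$. If $P\ge\frac15$, then a) gives $S(q)\ge2P^{1/8}\ge1+P^{1/3}\ge1+\lambda_1$, where the middle inequality holds by concavity in $P^{1/3}$. So let $P<\frac15$. Denote by $q_j$ the squared distance from the real span of vectors realizing $\lambda_1,\dots,\lambda_j$. Its minimum on the quotient lattice is at least $\lambda_{j+1}-\frac14(\lambda_1+\dots+\lambda_j)$.

If $\lambda_1+\lambda_2+\lambda_3>2$, then $\lambda_2\ge\lambda_2\lambda_3>1-\lambda_1$. Hence $\lambda_1(1-\lambda_1)$ and $\lambda_1^3$ are both less than $\frac15$, so that $\lambda_1<\frac27$. Thus $S(q)\ge S(q_1)\ge2-\frac52\lambda_1\ge1+\lambda_1$.

Otherwise $S(q_3)\ge1$. The form $q_3+(q-q_3)/\lambda_1$ has minimum at least $1$, and so b) gives $S(q)\ge2\lambda_1+(1-\lambda_1)S(q_3)\ge1+\lambda_1$.
\end{proof}

\section{Units and small norms}\label{s:3}

In Sections \ref{s:3}--\ref{s:5} we assume that \emph{each element of $\co^+$ is represented over $\co$ by some $\Z$-form}.

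Given a representation of $\alpha\in\co^+$, let $M$ be the $\Z$-span of its coordinates. Then $\alpha$ is the value of a $\Z$-form $Q$ at a basis of $M$ (cf.\ \cite[Proposition 3.1]{KY1}). We always work with such representations and denote their rank by $k$. Let $G$ be the Gram matrix of $2Q$. For $\delta\succ0$ we have $\tau(\delta\alpha)=S(q)$, where $q(x)=\tau(\delta x^2)$ on $M$. Thus
\begin{equation}\label{e:ck}
\tau(\delta\alpha)\ge c_k\,\tau(\delta x^2)\quad\text{for some non-zero }x\in M.
\end{equation}

If $k\le5$, then $2Q$ is a sum of squares of integral linear forms by the theorem of Mordell and Ko \cite{Ko}. The sum of these linear forms vanishes modulo $2$, and so
\begin{equation}\label{e:mk}
2\alpha=x_1^2+\dots+x_N^2,\qquad x_i\in\co\setminus\{0\},\qquad x_1+\dots+x_N\in2\co.
\end{equation}
Write $A(a,b)=a^2+ab+b^2=\frac12(a^2+b^2+c^2)$, where $c=-a-b$. If $N\le2$, then $\alpha=a^2+b^2$ with $a,b=\frac12(x_1\pm x_2)$, where we put $x_2=0$ if $N=1$. If $N=3$, consider the four elements $\frac12(x_1\pm x_2\pm x_3)$. Either one of them vanishes and $\alpha=A(x_1,\pm x_2)$, or they give an expression \eqref{e:mk} with $N=4$.

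\begin{lemma}\label{l:units}
a) Totally positive units are squares, and there are units of all signatures.

b) Every unit $\eta\equiv1\pmod{4\co}$ is totally positive.

c) Every non-unit $y\ne0$ equals $z\alpha$ with $z\in\co$ and a non-square $\alpha\in\co^+$, and $\nu(y)>1.88$. If $y,\delta\succ0$, then $\tau(\delta y)\ge\frac32\tau(\delta x^2)$ for some non-zero $x\in\co$.
\end{lemma}

For maximal orders of degree $d\le43$, part a) is \cite[Corollary 4.5]{KY1}. Part b) is a classical consequence of a).

\begin{proof}
Taking $\delta=1/\alpha$ in \eqref{e:ck} shows that $\nu(\alpha)\ge c_k$.

a) A totally positive unit thus has $k=1$, and so it is a square. The group $\co^\times/\co^{\times2}$ of order $2^d$ therefore embeds into the group of signatures.

b) Let $\varepsilon$ be a unit that is negative at exactly one given real place. As $K(\sqrt\eta)/K$ is unramified at all finite places, the Hilbert symbol $(\eta,\varepsilon)$ is trivial at all the other places. By reciprocity, $\eta$ is positive at the given one.

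c) Multiply $y$ by a unit to make it totally positive. If the result is a square, pass to its square root and use induction on the norm. This gives $y=z\alpha$. If $\alpha$ is decomposable or $k\ge3$, then $\nu(\alpha)\ge2$. Otherwise $\alpha=A(a,b)$ with $abc\ne0$, since a reduced form of rank at most $2$ is a sum of copies of $X^2$, $Y^2$, and $A(X,Y)$. Then $4\alpha^3\succeq27(abc)^2$ gives $\nu(\alpha)\ge3/\sqrt[3]4>1.88$. For the last claim, apply \eqref{e:ck} first to $\alpha$ and then to $z$, noting that $\alpha=jx^2$ with an integer $j\ge2$ if $k=1$.
\end{proof}

Call an element of $\co$ \emph{small} if all its conjugates lie in $[-2,2]$.

\begin{lemma}\label{l:small}
The small elements generate $\Z$, $\Z[\zeta_5+\zeta_5^{-1}]$, or $\Z[\zeta_7+\zeta_7^{-1}]$.
\end{lemma}

\begin{proof}
By Kronecker's theorem, an irrational small element generates $\Z[z_l]$, where $z_l=2\cos(2\pi/l)$, $l\ge5$, and $l\not\equiv2\pmod4$. Suppose that $l$ is not a prime power. If $4\mid l$, then $2+z_l$ is a totally positive unit. Its square root $z_{2l}$ lies in $\co$, and hence so does $\sqrt2$, contrary to Lemma \ref{l:units}c). If $l$ is odd, the square root of the unit $2-z_l$ generates $\Z[z_{4l}]$, and we are in the previous case.

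So $l$ is a power of a prime $p$, and $\nu(2-z_l)=p^{2/\varphi(l)}>1.88$ forces $l=5$ or $7$. These cannot both occur, as $\nu(z_5^2+z_5z_7+1)=29^{1/6}<1.88$.
\end{proof}

\section{Orders containing cyclotomic integers}\label{s:4}

Let $p\in\{5,7\}$, $\zeta=\zeta_p$, $F=\Q(\zeta+\zeta^{-1})$, and $n=[F:\Q]=(p-1)/2$. In this section we assume that $\co_F\subsetneq\co$, and we reach a contradiction.

The letters $\theta,\theta',\theta_j$ denote conjugates of $-\zeta-\zeta^{-1}$, i.e., roots of $X^2-X-1$ or $X^3-X^2-2X+1$. Then $2-\theta$ is a unit and $2+\theta$ generates the prime above $p$. The field $F$ has narrow class number one. It has a universal $\Z$-form \cite{Ma,KY1}, so Lemma \ref{l:units} applies also to $\co_F$.

Put $\cN(\alpha)=\nu(\alpha)^n$; on $F$ this is the absolute value of the norm to $\Q$. We say that $\alpha\in\co^+$ is of \emph{$F$-type} if $\alpha=\gamma\varepsilon^2$ with $\gamma\in\co_F$ and a unit $\varepsilon$. Let
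\[\cT=\{A(a,b):a,b\in\co\text{ linearly independent over }F\},\qquad B=\min_{\beta\in\cT}\cN(\beta).\]

\begin{lemma}\label{l:red}
If $\alpha\in\co^+$ is not of $F$-type and $\delta\succ0$, then $\tau(\delta\beta)\le\tau(\delta\alpha)$ for some $\beta\in\cT$. In particular, $\cN(\alpha)\ge B$.
\end{lemma}

\begin{proof}
The second claim follows by taking $\delta=1/\alpha$. For the first one, it suffices to find $F$-independent $a,b$ with $q(a)+q(b)\le\tau(\delta\alpha)$, as one of $A(a,\pm b)$ then works. For $k\ge6$ they exist by Lemma \ref{l:trace}c), since $n\le3$.

Let $k\le5$, and suppose first that the $x_i$ in \eqref{e:mk} do not lie on one $F$-line. By the remarks after \eqref{e:mk}, we may assume that $N\ge4$. Let $q(x_1)$ be the least of the $q(x_i)$. If at least two $x_i$ lie outside $Fx_1$, take $x_1$ and the shortest of them. If only $x_N$ does, choose the signs in $w=x_1\pm\dots\pm x_{N-1}$ so that $q(w)\le\sum_{i<N}q(x_i)$. Take $\frac12(x_N\pm w)$ if $w\ne0$, and $\frac12x_N,x_1$ if $w=0$.

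If all the $x_i$ lie on one $F$-line, this line meets $\co$ in $\co_Fy$ for some $y$, and $\alpha=\gamma y^2$ with $\gamma\in\co_F$. A totally positive associate $\alpha'$ of $y$ is not of $F$-type, and it has smaller norm than $\alpha$. By \eqref{e:ck} for $\alpha/\alpha'$, we have $\tau(\delta\alpha)\ge\tau(\delta x^2\alpha')$ with $0\ne x\in\co$. As $x^2\cT\subset\cT$, we conclude by induction on the norm.
\end{proof}

Call $\xi=a-\zeta b\in\co[\zeta]$ \emph{generic} if $a,b$ are $F$-independent, and write $|\xi|^2=\xi\bar\xi$. The elements $|\xi|^2$ with generic $\xi$ are precisely all the $a^2+\theta ab+b^2$ with $F$-independent $a,b\in\co$. Let $H$ be the minimum of $\cN(|\xi|^2)$ over generic $\xi$.

\begin{lemma}\label{l:HB}
a) If $\xi$ is generic, then $|\xi|^2$ is associated neither to $1$ nor to $2+\theta$.

b) We have $H^3\le B^3-B^{3/2}$ if $p=5$, and $H^3\le B^3-B^2-8B$ if $p=7$.
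\end{lemma}

\begin{proof}
a) After scaling by a unit we would have $|\xi|^2=1$ or $4-\theta^2$. As $4|\xi|^2=(2a+\theta b)^2+(4-\theta^2)b^2$ and symmetrically, either $2a+\theta b$ and $2b+\theta a$, or $a$ and $b$, are small. Then $a,b\in F$ by Lemma \ref{l:small}.

b) Let $\beta=A(a,b)$ attain $B$, and put $c=-a-b$ and $\rho=(abc)^2/\beta^3$. Then $0\prec\rho\prec1$ and $\nu(\rho)\ge B^{-3/n}$. The product of the values of $X^2+\theta XY+Y^2$ at $(a,b)$, $(b,c)$, $(c,a)$ equals $\beta^3(2-\theta+(\theta-1)^3\rho)$. Multiplying over all $\theta$ gives $\beta^6(1-\rho-\rho^2)$ for $p=5$ and $\beta^9(1-\rho-9\rho^2+\rho^3)$ for $p=7$. Now use the superadditivity of $\nu$.
\end{proof}

\begin{lemma}\label{l:H}
We have $H\le11$ if $p=5$, and $H\le48$ if $p=7$.
\end{lemma}

\begin{proof}
As $H<B$, the minimum $H$ is attained by an element of $F$-type, and so $H\in\Z$.

Let $\delta=n(2+\theta_1)/p$ and $q(x)=\tau(\delta x^2)$. Note that $(3/\nu(\delta))^n$ equals $11.25$ or $49$. Choose units $e_1,\dots,e_n\in\co_F$ with $\delta e_j^2=n(2+\theta_j)/p$. One computes
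\begin{equation}\label{e:ej}
\tau(\delta e_j^2)=\tau(\delta e_j^2\theta_j)=1,\qquad\tau(\delta e_j^2\theta_j^2)=2.
\end{equation}
Since $\delta/n$ generates the codifferent of $F$, the $e_j$ form an orthonormal basis of $(\co_F,q)$.

Let $t$ be the minimum of $q$ on $\co\setminus F$, and $s$ the minimum of $\tau(\delta\beta)$ on $\cT$. The elements $A(x,\pm1)$ show that $s\le t+1$. If $t\le2$, then $H<B\le(3/\nu(\delta))^n$ and we are done. So let $t>2$. Then
\begin{equation}\label{e:s}
\tau(\delta\alpha)\ge s\quad\text{for every non-unit }\alpha\in\co^+\setminus F,
\end{equation}
and the inequality is strict if $\alpha$ is of $F$-type. Indeed, if $\alpha=\gamma\varepsilon^2$, then Lemma \ref{l:units}c) for $\gamma\in\co_F$ gives $\tau(\delta\alpha)\ge\frac32t>s$. Otherwise Lemma \ref{l:red} applies.

Equip $K$ with the scalar product $\tau(xy)$, and let $x^\perp$ be the component of $x$ orthogonal to $F$. Among all $\beta\in\cT$ with $\tau(\delta\beta)=s$, choose one with the longest $\beta^\perp$. Write $\beta=\frac12(a^2+e^2+c^2)$ with $a+e+c=0$. As $s<\frac32t$, exactly one of $a,e,c$ lies in $F$, say $e$, and $q(e)\le2$. If $q(e)=2$, then $s=t+1$ and $q(a)=q(c)=t$. Then $a$ is not $q$-orthogonal to some $e_j$, and one of $A(a,\pm e_j)$ contradicts the minimality of $s$. Hence $e=\pm e_j$. Put $\theta=\theta_j$ and
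\[\beta_1=a^2+\theta ae+e^2,\qquad\beta_2=c^2+\theta ce+e^2.\]
These are non-units by Lemma \ref{l:HB}a). We have $\beta_1+\beta_2=2\beta+(1-\theta)e^2$, and so $\tau(\delta\beta_1)+\tau(\delta\beta_2)=2s$ by \eqref{e:ej}.

Suppose that $\beta_1,\beta_2\notin F$. By \eqref{e:s}, both satisfy $\tau(\delta\beta_i)=s$ and neither is of $F$-type. As $\beta^\perp$ is the midpoint of the distinct vectors $\beta_1^\perp,\beta_2^\perp$, one of them, say $\beta_1^\perp$, is longer than $\beta^\perp$. Apply Lemma \ref{l:red} to $\beta_1$ with the weight $\delta-\eta\beta_1^\perp$ for a sufficiently small rational $\eta>0$. We obtain $\beta'\in\cT$ with $\tau(\delta\beta')=s$ and $\tau(\beta_1^\perp\beta')\ge\tau(\beta_1^\perp\beta_1)$. Then $\beta'^\perp$ is at least as long as $\beta_1^\perp$, contrary to the choice of $\beta$.

So we may assume that $\beta_1\in F$. Replacing $\delta,a$ by $\delta e^2,a/e$, we may also assume that $e=1$. Then $\gamma=a^2+\theta a+1\in\co_F$, so $a$ is quadratic over $F$ with relative trace $-\theta$. Put $T=\tau(\delta\gamma)\in\Z$. By \eqref{e:ej},
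\[\tau(\delta a)=-\tfrac12,\qquad\tau\bigl(\delta(a+\tfrac\theta2)^2\bigr)=T-\tfrac12,\qquad s=T+\tfrac12.\]
If $T\le3$, then $H\le\cN(\gamma)\le(3/\nu(\delta))^n$. For $p=7$, equality would force $\gamma=7/(2+\theta)$ and $\nu(a)=\nu(\gamma-1)^{1/2}=13^{1/6}$, which Lemma \ref{l:units}c) excludes.

It remains to rule out $T\ge4$. Let $r\in F\otimes\R=\R^n$ be the positive square root of $(a+\frac\theta2)^2$. For $j\in\co_F$ with $\tau(\delta j)=T$, the coordinates of $v=\delta(j-\frac\theta2-r)$ have mean at least $T-\frac12-\sqrt{T-1/2}>1.62$. The lattice $\delta\co_F$ has the basis $n(2+\theta_i)/p$, and its vectors of mean zero form the root lattice $A_{n-1}$ dilated by $n/\sqrt p$. Thus we can choose $j$ so that each coordinate of $v$ differs from the mean by at most $1/\sqrt5$ if $p=5$, and $2/\sqrt7$ if $p=7$. All the coordinates then exceed $\nu(\delta)$, which is $0.89\ldots$ or $0.81\ldots$. Hence $\delta(a+j)\succ\nu(\delta)$, so $a+j$ is a totally positive non-unit. But $\tau(\delta(a+j))=T-\frac12<s$, contrary to \eqref{e:s}.
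\end{proof}

\begin{prop}\label{p:cyc}
The assumption $\co_F\subsetneq\co$ is impossible.
\end{prop}

\begin{proof}
Let a generic $\xi$ attain $H$. After scaling by a unit, $|\xi|^2=\gamma\in\co_F$. By Lemmas \ref{l:HB}a) and \ref{l:H}, $\gamma$ is a prime of $F$ not dividing $p$, and we may take it from this list:
\[
\begin{array}{c|ccc|cccccc}
p&5&5&5&7&7&7&7&7&7\\\hline
\gamma&2&3&2+\theta^2&2&1+\theta^{-2}&3&3+\theta&2+\theta^2&2+\theta^{-2}\\
H&4&9&11&8&13&27&29&41&43\\
\cN(\gamma-1)&1&4&5&1&1&8&7&13&13
\end{array}
\]
Let $\eta$ run over the $2p$-th roots of unity. We first show that every $\xi-\eta$ is generic.

Suppose not. Multiplying by $\bar\eta$, we may assume that $\xi=1+z\omega$ with $z\in\co\setminus F$ and $\omega\in\Z[\zeta]$. The minimal polynomial of $z$ over $F$ is $X^2+bX-g$, where $b=(\omega+\bar\omega)/|\omega|^2$ and $g=(\gamma-1)/|\omega|^2\succ0$. As $\nu(z)^2=\nu(g)<3$, the element $z$ is a unit by Lemma \ref{l:units}c). Rescaling $z$ and $\omega$, we arrange that $g=1$, so that $b^2\preceq4/(\gamma-1)$. The relative norm of $z^2+\theta'z+1$ is $4+b^2-\theta'^2$, and so for every $\theta'$,
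\begin{equation}\label{e:deg}
H^2\le\cN(4+b^2-\theta'^2)<4^nH/\cN(\gamma-1).
\end{equation}
This leaves only $\gamma=2$ and $\gamma=1+\theta^{-2}$. Then $\omega$ or $\theta\omega$ is a root of unity, so that $(\gamma-1)b^2$ equals $4$ or some $\theta_j^2$. In the first case $z+b/2\in\co$ has $\nu(z+b/2)=\nu(\gamma)^{1/2}$, contrary to Lemma \ref{l:units}c). In the second case with $\gamma=2$, any $\theta'\ne\theta_j$ gives $\cN(4+b^2-\theta'^2)<4^n=H^2$ by the AM--GM inequality. With $\gamma=1+\theta^{-2}$, the choice $\theta'=2-\theta^2$ gives the norm $64$, $43$, or $29$. All of these contradict \eqref{e:deg}.

Thus $\cN(|\xi-\eta|^2)\ge H$ for all $\eta$. Put $\Lambda=\min(B,H+1)/H$. If $\cN(|\xi-\eta|^2)<\Lambda H$, then $|\xi-\eta|^2$ is of $F$-type and is associated to a conjugate $\gamma'$ of $\gamma$. Modulo a fixed prime of $K(\zeta)$ above $\gamma'$, we then have $\xi\equiv\eta$ or $\bar\xi\equiv\bar\eta$. For $\gamma\ne2$ this allows at most two $\eta$ for each $\gamma'$, and at most one for $\gamma'=\gamma$, where $\xi\bar\xi\equiv0$. For $\gamma=2$ it allows at most two $\eta$. Hence at least $2p-(2n-1)=p+2$ of the $\eta$ satisfy $\cN(|\xi-\eta|^2)\ge\Lambda H$. Since $\prod_\eta|\xi-\eta|^2=|\xi^{2p}-1|^2\preceq(\gamma^p+1)^2$, we get
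\begin{equation}\label{e:last}
\Lambda^{p+2}\le\cN(1+\gamma^{-p})^2.
\end{equation}
By Lemma \ref{l:HB}b), we have $\Lambda^3>1+H^{-3/2}$ for $p=5$. For $p=7$ it gives $\Lambda>1+\frac1{3H}$, and $\Lambda>1.04$ when $H=13$. This yields
\[
\begin{array}{c|cccc}
H&4&9,\,11&13&8,\,27,\,29,\,41,\,43\\\hline
\Lambda^{p+2}>&1.31&1.06&1.423&1.07\\
\cN(1+\gamma^{-p})^2<&1.14&1.03&1.413&1.05
\end{array}
\]
and so \eqref{e:last} fails in every case.
\end{proof}

\section{Elements of small trace}\label{s:5}

We now assume that $\co\ne\Z$ and that all its small elements are rational. Put
\[t=\min\{\tau(x^2):x\in\co\setminus\Z\}.\]

\begin{theorem}[\cite{LW}]
A totally positive algebraic integer $\alpha$ satisfies $\tau(\alpha)>1.79$, unless its minimal polynomial is $X-1$, $X^2-3X+1$, $X^3-5X^2+6X-1$, $X^4-7X^3+14X^2-8X+1$, or $X^4-7X^3+13X^2-7X+1$.
\end{theorem}

For the irrational exceptions, $\alpha-2$ or (in the last case) $\alpha+\alpha^{-1}-3$ is small and irrational. Hence $t>1.79$.

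The variance $\tau(x^2)-\tau(x)^2$ is at least $t-\frac14$ on $\co\setminus\Z$. Lemma \ref{l:trace}b) therefore gives
\begin{equation}\label{e:var}
\tau(\alpha)\ge c_j(t-\tfrac14),\quad\text{where $j$ is the rank of }M/(M\cap\Q),
\end{equation}
for every $\alpha\in\co^+\setminus\Z$. It follows that $\tau(\alpha)\ge t$. This is clear for $j\ge2$. For $j=1$, $\alpha$ is the value of a non-negative integral quadratic polynomial at some $x\notin\Z$. Either its leading coefficient is at least $2$ and $\tau(\alpha)\ge2(t-\frac14)$, or after translating $x$ we have $\alpha\succeq x^2$ or $\alpha\succeq\frac12(x^2+(x+1)^2)$.

We say that $y\in\co\setminus\Z$ is
\begin{itemize}
\item \emph{long} if $\tau(y^2)\ge\min(4t,3t+3)$, and moreover $\tau(y^2)>8$ unless $y\in2\co$;
\item \emph{triangular} if $y=p_1+p_2+p_3$ with $p_j\in\co\setminus\Z$ and $p_1p_2+p_2p_3+p_3p_1=0$;
\item \emph{reciprocal} if $y=w+w^{-1}-1$ for a unit $w$;
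\item \emph{gapped} if $y(y-2)\succ0$.
\end{itemize}

\begin{prop}\label{p:types}
Every non-unit $y\in\co\setminus\Z$ is of one of these four kinds, and $\tau(y^2)\ge2t+1$.
\end{prop}

\begin{proof}
The inequality is clear for long $y$. Write $y=z\alpha$ as in Lemma \ref{l:units}c).

\emph{1. $\alpha$ is decomposable.} Then $y=y_1+y_2$ with $y_1y_2\succ0$. If $y_1y_2\in\Z$, then $y$ is gapped, and $\tau(y^2)\ge2t+2$ as $y_1,y_2\notin\Z$. Otherwise $y^2=(y_1-y_2)^2+4y_1y_2$ shows that $y$ is long.

\emph{2. $\alpha=A(a,b)$.} With $c=-a-b$, the non-zero elements $p_1=-zbc$, $p_2=-zca$, $p_3=-zab$ have sum $y$ and satisfy $p_1p_2+p_2p_3+p_3p_1=0$. At most one of them is rational, and $y^2=\sum p_j^2$, so $\tau(y^2)\ge2t+1$. If $y$ is not triangular, we may assume that $p_1\in\Z$. For $p_1=1$, it is reciprocal with $w=p_2+1$. For the other values of $p_1$ it is gapped, because
\begin{equation}\label{e:cone}
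(y-p_1)(y+3p_1)=(p_2-p_3)^2.
\end{equation}

In all the remaining cases we show that $y$ is long.

\emph{3. $k\le5$.} As $\alpha$ is indecomposable, no proper subsum of the $x_i$ in any expression \eqref{e:mk} lies in $2\co$. In particular, no two $x_i$ are proportional over $\Q$, and so for each $i$ at most one of the products $zx_ix_j$ is rational. If $N\ge5$, then $4y^2=\sum_{i,j}(zx_ix_j)^2$ gives $\tau(y^2)\ge5t$. As $N\le2$ is impossible, let $N=3$ or $4$, and put $x_4=0$ if $N=3$.

Consider three quadruples: $(x_1,\dots,x_4)$, and the elements $\frac12(x_1\pm x_2\pm x_3\pm x_4)$ with an even, respectively odd, number of minus signs. After omitting zeros, each of them gives an expression \eqref{e:mk}. Expanding shows that
\[3y^2=\sum(z\ell\ell')^2,\]
where the sum is over the $18$ pairs $\ell,\ell'$ of entries of the same quadruple. If no entry is zero, at most six terms are rational and $\tau(y^2)\ge4t+2$.

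Otherwise we may assume that $x_4=0$. The last two quadruples then coincide, and they contain no zero, as we are not in Case 2. If at most one of their six products $z\ell\ell'$ is rational, then $\tau(y^2)\ge4t+1$. If two are rational, say $u$ and $v$, they come from complementary pairs, and $u-v=\pm zx_ix_j\ne0$ for some $i<j\le3$. Then $3\tau(y^2)\ge10t+2u^2+2v^2+(u-v)^2\ge10t+8$. Each of these bounds shows that $y$ is long.

\emph{4. $G$ is $E_6$, $E_7$, or $E_8$.} Write $2\alpha=(v,v)$ with $v\in E_k\otimes\co\subset E_8\otimes\co$. The Weyl group of $E_8$ has only one invariant of degree $4$ up to scaling, and averaging over the sphere determines the constant in
\[6048\,y^2=\sum\bigl(z\,(r,v)(r',v)\bigr)^2.\]
Here the sum is over the $240\cdot126$ ordered pairs of orthogonal roots. The kernel of $r\mapsto(r,v)$ on $E_8\otimes\Q$ has dimension at most $2$, so it contains at most $6$ roots. For $r$ outside the kernel, the roots $r'$ that give a rational product lie in a space of dimension at most $3$, so there are at most $12$ of them. Thus $\tau(y^2)\ge234(114t+6)/6048>4.41t+0.23>8$.

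\emph{5. $k\ge6$ and $\kappa^2>5$.} By Lemma \ref{l:trace}a) with the weight $z^2\alpha$, we have $\tau(y^2)\ge\kappa\,\tau(z^2x^2\alpha)$ for a non-zero $x\in M$. The element $z^2x^2\alpha$ is the value of $Q$ at a basis of $zxM$. With the weight $1$, this lattice has $\lambda_1\ge1$ and $\lambda_2\ge t$. Hence $\tau(y^2)\ge5t^{5/6}$, which suffices for $1.79<t\le4$. For $t>4$, \eqref{e:var} gives $\tau(y^2)\ge4t-1>3t+3$.
\end{proof}

Next we need a few inequalities in one variable. Write
\[L_X(a,b,c,e)=a\log|X|+b\log|X-1|+c\log|X-2|+e\log|X^2-3X+1|.\]
If $a,b,c,e\ge0$ and $X\in\co\setminus\{0,1,2\}$, then the average of $L_X$ over the conjugates of $X$ is non-negative. Put
\begin{align*}
F_1(X)&=X-L_X(0.75,0.56,0.2,0.3),&F_4(X)&=X^2-L_X(2.48,3.05,1.3,0.35),\\
F_2(X)&=X-L_X(1.22,0.36,0.1,0),&F_5(X)&=X-L_X(4,2,2,0),
\end{align*}
and $F_3(X)=F_1(-\frac43X)+\frac34F_2((X+2)(X+3))$.

\begin{lemma}\label{l:aux}
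Away from the singularities, we have $F_1>1.645$ and $F_3>2.6$ on $(0,\infty)$, $F_2>1.275$ on $[-\frac14,\infty)$, $F_4>4$ on $(-\infty,-4]\cup(0,\infty)$, and $F_5>2.5$ on $[-\frac14,2)\cup[30,\infty)$.
\end{lemma}

\begin{proof}
The singularities cut these sets into intervals on which the functions are convex. For $F_3$, note that $F_2$ is increasing and convex on $[6,\infty)$. The minimum on each interval is thus attained at an endpoint or at the unique zero of the derivative. These points and the truncated values are as follows.
\[
\begin{array}{c|l|l}
&\text{points}&\text{values}\\\hline
F_1&0.206,\ 0.595,\ 1.560,\ 2.238,\ 3.512&1.660,\ 1.675,\ 1.649,\ 1.906,\ 1.662\\
F_2&-0.25,\ 0.611,\ 1.654,\ 2.416&1.279,\ 1.519,\ 1.299,\ 1.302\\
F_3&0.553&2.658\\
F_4&-4,\ 0.276,\ 0.496,\ 1.606,\ 2.412,\ 2.850&4.14,\ 4.03,\ 4.04,\ 4.06,\ 4.03,\ 4.05\\
F_5&-0.25,\ 0.569,\ 1.591,\ 30&3.22,\ 3.79,\ 2.57,\ 2.99
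\end{array}
\]
\end{proof}

Call $y\in\co\setminus\Z$ \emph{admissible} if it is of one of the four kinds above, and put $f(y)=\tau((y-1)^2)$.

\begin{lemma}\label{l:adm}
a) If $w\notin\Z$ is a unit, then $4-w$ is admissible. In particular, for each $x\in\co\setminus\Z$, one of $2\pm x$ is admissible.

b) We have $f(y)\ge\min(\frac52t-1,2t+\frac12)$ for long $y$, $f(y)\ge3t-2$ for triangular $y$, and $f(y)\ge2t+1$ for gapped $y$.

c) If $y$ is reciprocal, then it has no conjugates in $[-3,1]$, $f(y)>4$, and $f(y)\ge2t-2$.
\end{lemma}

\begin{proof}
a) Non-units are admissible by Proposition \ref{p:types}. If $y=4-w$ is a unit, then $(w-4)/w\succ0$ by Lemma \ref{l:units}b). Thus $y(y-4)\succ0$ and $y$ is gapped.

b) For the first two bounds use $2(y-1)^2=y^2+(y-2)^2-2$ and
\begin{equation}\label{e:tri}
\textstyle\sum_j(p_j-1)^2=(y-1)^2+2.
\end{equation}
If $y$ is gapped, then $(y-1)^2\succ1$, so $y-1$ is a non-unit and Proposition \ref{p:types} applies.

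c) The first claim is clear, and the second follows by averaging $F_4$ over the conjugates of $y-1$. Finally, $(w-2)^2+(w^{-1}-2)^2=(y-1)^2+2$.
\end{proof}

\begin{prop}\label{p:t2}
We have $t\le2$.
\end{prop}

\begin{proof}
Suppose that $t>2$. Choose $x$ attaining $t$ such that $x+2$ is admissible, and let $\mu=\tau(x)$. By minimality, $|\mu|\le\frac12$. As $\tau((x+2)^2)\le t+6$ and $f(x+2)=t+2\mu+1\le t+2$, the element $x+2$ must be reciprocal, say $x+3=w+w^{-1}$. Lemma \ref{l:adm}c) gives
\begin{equation}\label{e:tmu}
3-2\mu<t\le3+2\mu,
\end{equation}
so that $\mu>0$ and $t\le4$.

Since $\tau((x+1)^2)<2t+1$, the element $x+1$ is a unit, and so $3-x$ is admissible. By \eqref{e:tmu},
\[\tau((3-x)^2)=t+9-6\mu<\min(4t,3t+3),\qquad f(3-x)=t+4-4\mu<\min(3t-2,2t+1).\]
Thus $3-x$ is reciprocal as well, and all the conjugates of $x$ lie in $(-\infty,-5)\cup(-1,2)\cup(6,\infty)$. Averaging $F_5$ over the conjugates of $x^2-x$ gives $t-\mu>\frac52$. With \eqref{e:tmu}, this implies $t>\frac83$.

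The elements $4-w$ and $4-w^{-1}$ are admissible, and $f(4-w)+f(4-w^{-1})=t+7$. As $t>\frac83$, each bound in Lemma \ref{l:adm}b) is at least $t+3$, while $f>4$ for reciprocal elements. Hence both elements are reciprocal, so $w^{\pm1}$ have no conjugates in $[3,7]$. Every conjugate of $x$ in $(-1,2)$ is therefore less than $\frac13$. But $X^2-3\log|X^2(X+1)|>5$ both on $(-1,\frac13)$, where $|X^2(X+1)|\le\frac4{27}$, and for $|X|>5$. Averaging gives $t>5$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:class}]
By Lemma \ref{l:small} and Proposition \ref{p:cyc}, it remains to show that the assumption of this section is impossible.

As $t\le2$, Lemma \ref{l:adm} gives $f(y)\ge3t-2$ for all admissible $y$. Therefore
\begin{equation}\label{e:star}
\tau(v^2)+2|\tau(v)|\ge3t-3\quad\text{for all }v\in\co\setminus\Z.
\end{equation}
Consider the finite non-empty set
\[\cX=\{x\in\co\setminus\Z:\tau(x^2)\le2,\ |\tau(x)|\le\tfrac12,\ x+2\text{ is admissible}\}.\]
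Let $x\in\cX$, $\mu=\tau(x)$, and $y=x+2$. We have $\tau(y^2)\le8$ and $f(y)\le4$, and $y\notin2\co$ since $\tau(x^2)<4t$. So $y=p_1+p_2+p_3$ is triangular. Put $T_j=\tau((p_j-1)^2)$, $\mu_j=\tau(p_j-1)$, and $u_j=y-p_j\ne0$. By \eqref{e:tri},
\[\textstyle\sum T_j\le5+2\mu,\qquad\sum\mu_j=\mu-1.\]

We claim that some $u_j$ equals $1$. Suppose not. By \eqref{e:cone}, the conjugates of $u_j/y$ lie in $(0,\frac43]$. If $u_j\ne2$, then $F_1(u_j)+\frac34F_2(x^2-x)>2.6$ holds in every embedding. Where $y>0$, this follows from the bounds on $F_1$ and $F_2$. Where $y<0$, it follows from the bound on $F_3(-y)$, since $F_1$ increases on $(-\infty,0)$. Averaging gives $\tau(u_j)>2.6-\frac34(2-\mu)$, and hence
\[\mu_j=1+\mu-\tau(u_j)<0.025.\]
This last inequality is trivially true also if $u_j=2$. If at most one $\mu_j$ is positive, then $\sum|\mu_j|\le1.05-\mu$, and \eqref{e:star} gives $\sum T_j\ge9t-11.1+2\mu>5+2\mu$. If two are positive, it gives $\sum T_j\ge2(3t-3.05)+t>6$. Both are impossible, which proves the claim.

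So we may assume that $p_2+p_3=1$ and $\tau(p_2)\le\frac12$. Then $x+1=p_1=-p_2p_3$, that is, $x=g(p_2)$ for $g(X)=X^2-X-1$. From $t\le\tau(p_2^2)=1+\mu+\tau(p_2)\le2$ we see that $\mu>0$ and $\tau(p_2)>0$. In particular, all the elements of $\cX$ have positive trace. One of $\pm p_2$ lies in $\cX$ by Lemma \ref{l:adm}a), and so $p_2\in\cX$.

We have shown that $\cX\subset g(\cX)$, and hence $g(\cX)=\cX$. Thus $g$ permutes the finite set $Y$ of all conjugates of elements of $\cX$, and $Y\subset[-\frac54,\infty)$. The elements of $\cX$ are not small, so $R=\max Y>2$. As $g<2$ on $[-\frac54,2]$ and $g$ increases on $[2,\infty)$, we must have $g(R)=R$, i.e., $R=1+\sqrt2$. Then $\co$ contains the small element $\sqrt2$, a contradiction.
\end{proof}

\section{Number of unrepresented elements}\label{s:6}

We now drop the assumption made in Section \ref{s:3}. Let $F,K,\co$ be as in Theorem \ref{t:count}, $n=[F:\Q]$, and $d=mn$.

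Let $W$ be the space of real symmetric matrices indexed by the embeddings of $K$ whose entry at $(\sigma,\sigma')$ vanishes unless $\sigma|_F=\sigma'|_F$. It has dimension $d(m+1)/2$. For $x,y\in K$, let $x\circ y\in W$ have the entries $\frac12(\sigma x\cdot\sigma'y+\sigma'x\cdot\sigma y)$ in the allowed positions. The elements $x\circ y$ with $x,y\in\co$ generate a full lattice $\Sigma(\co)\simeq\operatorname{Sym}^2_{\co_F}\co$ in $W$.

Suppose that $\alpha=\sum a_{ij}x_ix_j$ is represented by a totally positive form over $\co_F$. Then $\sum(a_{ij}x_i)\circ x_j\in\Sigma(\co)$ is positive semidefinite and has the diagonal $(\sigma\alpha)_\sigma$. Conversely, a positive definite element of $\Sigma(\co)$ with this diagonal is a totally positive $\co_F$-valued quadratic form on $\co^*=\operatorname{Hom}_{\co_F}(\co,\co_F)$. Its value at the canonical element of $\co^*\otimes_{\co_F}\co$ is $\alpha$. Adding an orthogonal summand makes the module free, and so $\alpha\notin\mathcal E(\co)$.

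\begin{proof}[Proof of Theorem \ref{t:count}]
a) The order $\co$ contains a free $\co_F$-module of index $O(1)$. In a basis of this module, each of the $n$ blocks of $W$ is parametrized as $\Omega Y\Omega^T$ with a symmetric matrix $Y$. This map has determinant $(\det\Omega)^{m+1}$, and the product of the $n$ numbers $|\det\Omega|$ is $\asymp\Delta^{1/2}$. Thus $\Sigma(\co)$ has covolume $\asymp\Delta^{(m+1)/2}$.

By the unit theorem, the orbit of the lattice $\co\subset\R^d$ under positive diagonal matrices of determinant $1$ is compact. McMullen \cite{Mc} proved that every such compact orbit contains a well-rounded lattice. So there is a positive diagonal matrix $g$ with $\det g=\Delta^{-1/2}$ such that $g\co$ has a basis of vectors of length $O(1)$. The lattice $g\Sigma(\co)g$ then has covolume $\asymp1$ and is generated by bounded vectors. The entries of a positive semidefinite matrix are bounded by its diagonal. Hence, for $X\ge1$, only $O(X^{d(m+1)/2})$ elements $\alpha\in\co^+\setminus\mathcal E(\co)$ satisfy
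\begin{equation}\label{e:box}
g^2\alpha\in[0.8X,1.2X]^d.
\end{equation}

On the other hand, there is $x\in\co$ such that all the coordinates of $gx$ are $\sqrt X+O(1)$. For large $X$, we thus have $g^2x^2\in[0.9X,1.1X]^d$. The lattice $g^2\co$ has covolume $\Delta^{-1/2}$, so by van der Corput's theorem it has $\gg X^d\Delta^{1/2}$ points in $[-0.1X,0.1X]^d$. Adding them to $g^2x^2$ gives $\gg X^d\Delta^{1/2}$ solutions $\alpha\in\co^+$ of \eqref{e:box}, all of norm $\asymp X^d\Delta$. They are pairwise non-associated, since a unit $u$ with all conjugates in $[\frac23,\frac32]$ satisfies $|\mathrm N(u-1)|<1$.

Now take $X=c\Delta^{1/(d(m-1))}$ with a sufficiently small constant $c$. If $\Delta$ is large, then so is $X$, and at least half of these solutions lie in $\mathcal E(\co)$. This proves a).

b) Let the implied constants depend on $K$. For a positive integer $f$, the order $\co=\co_F+f\co_K$ has index $f^{d-n}$ in $\co_K$. Therefore
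\[\Delta^{m/(m-1)}\asymp f^{2d},\qquad\Delta^{(m+1)/(2m-2)}\asymp f^{d+n}.\]
The matrices in $\Sigma(\co_K)$ with zero diagonal form a full lattice $Z$ in the corresponding subspace of $W$. We have $f^2Z\subset\Sigma(\co)$, and $uZu=Z$ for each $u\in\co_K^\times$, viewed as a diagonal matrix.

Given $\alpha\in\co^+$, choose $u\in\co_K^\times$ so that all the conjugates of $u^2\alpha$ are $\asymp\nu(\alpha)$. Modify $1\circ\alpha$ by an element of $f^2Z$ to obtain $P\in\Sigma(\co)$ such that the off-diagonal entries of $uPu$ are $O(f^2)$. If $\nu(\alpha)/f^2$ is large, then $P$ is positive definite. Thus every $\alpha\in\mathcal E(\co)$ has norm $O(f^{2d})$.

After multiplying $\alpha\in\mathcal E(\co)$ by an element of $\co^{\times2}$, we may take $u$ from a fixed set of representatives of $\co_K^\times/\co^\times$. The lattice $u^2\co$ contains $f\co_K$ and has index $f^{d-n}$ in $\co_K$, so it has $O(f^{d+n})$ elements with all conjugates $O(f^2)$. The number of classes is therefore $O(f^{d+n}[\co_K^\times:\co^\times])$. The index is at most $h^{d-1}$, where $h$ is the exponent of the group $(\co_K/f\co_K)^\times$.

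It remains to make $h$ an arbitrarily small power of $f$ (cf.\ the small values of Carmichael's function \cite{EPS}). Fix $l$ and let $X$ be large. There are $\gg X/\log X$ primes $p\in(X,2X]$ that split completely in $K$. By Brun's upper bound sieve \cite{HR}, for all but $o(X/\log X)$ of them, $p-1$ has a prime factor $a\in[\log^2X,X^{1/l}]$. As $(p-1)/a\le2X/\log^2X$, some $l$ of these primes have the same cofactor $(p-1)/a$. Their product $f$ exceeds $X^l$, whereas $h\le2X^2$. Taking $l$ large completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
For $\Delta$ larger than a constant depending on $d$, use Theorem \ref{t:count}a) with $F=\Q$. For the remaining $\Delta$, Theorem \ref{t:class} provides one unrepresented element, which suffices after decreasing $c(d)$. The exponents are optimal by Theorem \ref{t:count}b).
\end{proof}

\end{document}
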